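\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\I}{\mathcal I}
\newcommand{\EE}{\mathbb E}

\title[Filling in thick parts of discrete subgroups]{Isoperimetric inequalities for the thick parts of arbitrary discrete subgroups of higher rank semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a semisimple Lie group whose simple factors have rank at least $k$. We prove that the thick part of every discrete subgroup of $G$ is undistorted below dimension $k$. In particular, it satisfies a quadratic isoperimetric inequality when $k\geq3$. The subgroup need not be arithmetic, finitely generated, or of finite covolume, and the constants depend only on $G$. We also prove an analogue, over local fields, in which the thin part is replaced by an arbitrary sparse subset of the quotient.
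\end{abstract}
\maketitle

\section{Introduction}

In what follows, a \emph{simple factor} is either a connected noncompact simple linear Lie group, or the group of rational points of a simply connected, almost simple, isotropic group over a nonarchimedean local field. Let $G$ be a finite product of simple factors. We call $G$ \emph{real} if all its factors are of the first kind. Let $X$ be the associated product of symmetric spaces and Euclidean buildings, with base point $o$. We put $d(g,h)=d_X(go,ho)$ and $|g|=d(1,g)$.

Roughly, a set $Z\subseteq G$ is \emph{undistorted below dimension $k$} if every complex in $G$ of dimension less than $k$ can be moved into $Z$, keeping fixed the part that is already there, while its volume grows by at most a constant factor. The precise definition is in Section \ref{coarse}. Work of Thurston and Gromov \cite{ECH,Gro} led Bux--Wortman \cite{BW} and Bestvina--Eskin--Wortman \cite{BEW} to the following statement, of which there are several variants according to how volume is measured.

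\begin{conjecture}\label{conj}
If $X$ has rank $k$, then every irreducible lattice in $G$ is undistorted below dimension $k$. In particular, its Dehn function is quadratic when $k\geq3$.
\end{conjecture}

For paths this is the theorem of Lubotzky--Mozes--Raghunathan \cite{LMR}. Dru\c{t}u \cite{Dru}, Young \cite{You13} and Cohen \cite{Coh} obtained quadratic or nearly quadratic Dehn functions for several families of lattices. Bestvina--Eskin--Wortman \cite{BEW} proved polynomial bounds below the number of factors, and Cesa \cite{Ces} proved a polynomial Dehn function for groups of relative type $A_n$, $n\geq2$, with at least two factors. Leuzinger--Young \cite{LY} settled the conjecture for real $G$, and a recent preprint of K\"ohl \cite{Koh} settles it for $S$-arithmetic groups over all global fields.

Each of these results concerns one arithmetic lattice at a time, and the proofs use the arithmetic structure of that lattice. We show that the phenomenon requires neither arithmeticity nor finite covolume.

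Suppose $G$ is real, fix a Euclidean norm on its Lie algebra $\mathfrak g$, and let $\Lambda\leqslant G$ be discrete. The \emph{discreteness radius} and the \emph{$\epsilon$-thick part} of $\Lambda$ are
\begin{align*}
\I(g)&=\inf\{\|Y\| \mid 0\neq Y\in\mathfrak g,\ g\exp(Y)g^{-1}\in\Lambda\},\\
G_\epsilon(\Lambda)&=\{g\in G\mid \I(g)\geq\epsilon\}.
\end{align*}
If $\Lambda$ is a lattice and $\epsilon$ is small, then $G_\epsilon(\Lambda)$ is at finite Hausdorff distance from $\Lambda$. So the real case of Conjecture \ref{conj} is a statement about thick parts.

\begin{theorem}\label{main}
Let $G$ be real, and suppose that each simple factor of $G$ has rank at least $k\geq2$. There is $\epsilon_0>0$ such that for every discrete subgroup $\Lambda\leqslant G$ and every $0<\epsilon\leq\epsilon_0$, the set $G_\epsilon(\Lambda)$ is undistorted below dimension $k$. The distortion constants depend only on $G$.
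\end{theorem}

The group $\Lambda$ may be thin or infinitely generated, it may have torsion of unbounded order, and it may have arbitrarily short closed geodesics. The range of dimensions is sharp, because $\mathbf{SL}_{k+1}(\mathbb Z)$ is exponentially distorted in dimension $k$ \cite{ECH}. Placing this group in one factor of a product shows that the least rank of a factor cannot be replaced by the total rank.

In Riemannian terms we obtain the following. We write $M_{\geq\epsilon}$ for the set of points of a manifold $M$ with injectivity radius at least $\epsilon$.

\begin{corollary}\label{riem}
Let $G$ be real, with all simple factors of rank at least $3$. There is a constant $C$, and for every $\epsilon>0$ there is $\epsilon'>0$, such that the following holds for every $M=\Lambda\backslash X$ with $\Lambda\leqslant G$ discrete and torsion-free. A loop of length $\ell\geq1$ in $M_{\geq\epsilon}$ that is null-homotopic in $M$ bounds a disk of area at most $C\ell^2$ in $M_{\geq\epsilon'}$.
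\end{corollary}

Our second theorem shows that the set being avoided need not be a thin part at all. It also applies to the products over local fields considered in \cite{Ces}, with the total rank. Let $L^2_0(\Lambda\backslash G)$ be the space of functions of mean zero if $\Lambda$ is a lattice, and all of $L^2(\Lambda\backslash G)$ otherwise. We call $\Lambda$ \emph{admissible} if no simple factor of $G$ fixes a nonzero vector in this space. For $E\subseteq\Lambda\backslash G$, let $E^+=\{yh\mid y\in E,\ |h|<1\}$. Let $\mu$ be Haar measure.

\begin{theorem}\label{sparse}
Suppose that $X$ has rank $k$, and that every simple factor of $G$ has rank at least $2$ and is defined over a field of characteristic other than $2$. There are $\eta,C>0$ with the following property. Let $\Lambda\leqslant G$ be an admissible discrete subgroup, and let $E\subseteq\Lambda\backslash G$ be such that $\mu(E^+)$ is finite and at most $\eta\,\mu(\Lambda\backslash G)$. Then there is a set $\widehat E\supseteq E$ with $\mu(\widehat E)\leq C\mu(E^+)$ such that
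$$Z=\{g\in G\mid \Lambda g\notin\widehat E\}$$
is undistorted below dimension $k$. The distortion constants depend only on $G$.
\end{theorem}

If $G$ has only one factor, then every discrete subgroup is admissible. By strong approximation, so are $\mathbf{SL}_{n+1}(\mathbb Z[\sqrt2])$, $\mathbf{SL}_{n+1}(\mathbb Z[1/p])$ and $\mathbf{SL}_{n+1}(\mathbb F_p[t,t^{-1}])$. If $\Lambda$ is a lattice and $E$ is the complement of a large compact set, then $Z$ is at finite Hausdorff distance from $\Lambda$. Thus the simplest case of Theorem \ref{sparse} recovers Conjecture \ref{conj} for the lattices that it covers.

In infinite covolume, the two arguments combine to give uniform filling inequalities at infinity.

\begin{corollary}\label{infinity}
Let $G$ be real and simple of rank $k\geq2$. There is $c>0$ with the following property. Let $\Lambda\leqslant G$ be discrete of infinite covolume, let $0<\epsilon\leq1$, and let $E\subseteq G$ be compact. Then there are a compact set $E'\subseteq G$ and a $\Lambda$-invariant set $Z$ with
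$$G_\epsilon(\Lambda)-\Lambda E'\ \subseteq\ Z\ \subseteq\ G_{c\epsilon}(\Lambda)-\Lambda E$$
that is undistorted below dimension $k$, with constants depending only on $G$.
\end{corollary}

Our bounds are on volumes and not on Lipschitz constants. We do not know whether Theorem \ref{main} has an analogue for all discrete subgroups in positive characteristic.

\subsection{Coarse complexes}\label{coarse}
The following extends the coarse manifolds of \cite{BEW}, except that we count simplices where they count vertices.

An \emph{$r$-coarse complex} in $Z\subseteq G$ is a finite simplicial complex $\Sigma$ with a map $\phi$ from its vertices to $Z$ such that $d(\phi(v),\phi(v'))\leq r$ for adjacent $v,v'$. Its volume, $\vol\Sigma$, is its number of simplices. Let $\Sigma_0$ be a subcomplex. A \emph{replacement for $\Sigma$ rel $\Sigma_0$} is a coarse complex $(\Sigma',\phi')$ that contains $(\Sigma_0,\phi)$ as a subcomplex and admits a homeomorphism $\Sigma'\to\Sigma$ that is the identity on $\Sigma_0$.

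A set $Z$ is \emph{undistorted below dimension $k$} if for every $r$ there are $r'$ and $C$ as follows. If $\Sigma$ is an $r$-coarse complex in $G$ with $\dim\Sigma<k$, and $\Sigma_0$ is a subcomplex in $Z$, then $\Sigma$ has an $r'$-coarse replacement $\Sigma'$ rel $\Sigma_0$ in $Z$ with $\vol\Sigma'\leq C\vol\Sigma$. We call $r'$ and $C$, as functions of $r$, the \emph{distortion constants}.

Given a complex $T$ and an integer $m\geq1$, cut the cone on $T$ into $m$ layers of equal height, and triangulate the resulting prisms using an ordering of the vertices of $T$. We call this the \emph{$m$-layer cone}. It contains $T$, and in bounded dimension its volume is at most a constant times $m\vol T$. Suppose $T$ is $r$-coarse and its image has diameter at most $m$. Since $X$ is $CAT(0)$, coning along geodesics to one of the vertices makes the $m$-layer cone a coarse complex in $G$, of a scale depending only on $r$ and $G$. In particular, a coarse loop of length $\ell$ bounds a coarse disk in $G$ whose volume is at most a constant times $\ell^2$.

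\subsection{Bounds}
Constants implied by $O(\cdot)$, and the words ``bounded'' and ``comparable'', may depend on $G$. They may also depend on the scale $r$ and on the constant $D$ of Section \ref{heights} when these are present. They never depend on $\Lambda$, on a particular height function, or on a particular complex.

\subsection{Sources of the method}
Three ideas come from Leuzinger--Young \cite{LY}: building random simplices from the building at infinity, bounding exponential moments of their depth, and using these moments to improve a polynomial bound to a linear one. Whitney covers were used for filling problems by Young \cite{You14}, following Lang--Schlichenmaier \cite{LS}. Our random labeling of vertices is in the spirit of Lee--Naor \cite{LN}.

In place of reduction theory we use a single averaging inequality, of the kind introduced by Eskin--Margulis--Mozes \cite{EMM}. Gelander--Levit--Margulis \cite{GLM} proved such an inequality for the discreteness radius along a suitably chosen regular element. We need singular directions too. We obtain them by combining the Zassenhaus lemma with quantitative nondivergence, a combination used in rank one by Buenger--Zheng \cite{BZ}.

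\section{Preliminaries}

\subsection{Parabolic subgroups and the building at infinity}\label{setup}
Group the simple factors into \emph{blocks}, so that $G=G_1\times\dots\times G_s$ and $X=X_1\times\dots\times X_s$, with each $X_j$ of rank at least $k\geq2$. For Theorem \ref{main} the blocks are the simple factors. For Theorem \ref{sparse} there is a single block.

We take $o$ to be a special vertex in each building factor. Its stabilizer $K$ is compact and acts transitively on the chambers of $\partial X$. Let $\nu$ be the $K$-invariant probability measure on the set of chambers. For $h$ in a compact subset of $G$, the measures $h_*\nu$ and $\nu$ are uniformly comparable. Fix $r_0$ and a Borel map $x\mapsto g_x$ from $X$ to $G$ with $d_X(g_xo,x)\leq r_0$.

Fix a matrix realization of each factor, and let $\|\cdot\|$ be the maximum of the operator norms. Then $\log\|g\|=O(1+|g|)$. The compact sets
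$$B_\epsilon=\{g\in G\mid \|g-1\|\leq\epsilon,\ \|g^{-1}-1\|\leq\epsilon\}$$
satisfy $B_\epsilon B_\epsilon\subseteq B_{3\epsilon}$ and $\mu(B_{3\epsilon})=O(\mu(B_\epsilon))$ for $\epsilon\leq1$.

Choose a maximal split torus $A$ whose flat contains $o$, and a Weyl sector at $o$ in this flat. In the real factors we take $A$ to be connected. For each simple root $\alpha$, choose $b_\alpha\in A$, in the corresponding simple factor, with $|\alpha(b_\alpha)|>1$ and $\beta(b_\alpha)=1$ for all other simple roots $\beta$. The translation vectors of the $b_\alpha$ span the sector. For a fixed large integer $m_0$, let $\mathcal B$ be the finite set of products
$$b_{\alpha_1}^{m_1}\cdots b_{\alpha_s}^{m_s},\qquad \alpha_j\text{ a simple root of }G_j,\quad m_j\in\{1,m_0\}.$$
Every element of $\mathcal B$ is noncentral in every block.

Call $z\in X$ \emph{balanced of radius $R$} if $|d_{X_j}(o_j,z_j)-R|\leq r_0$ for all $j$. The translation vectors of $\mathcal B$ span the cone of those vectors in the sector whose coordinate sums in the different blocks agree up to a factor $m_0$. So if $m_0$ is large enough, every balanced point is at bounded distance from a point
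\begin{equation}\label{bal}
\kappa\prod_{b\in\mathcal B}b^{t_b}\,o,\qquad \kappa\in K,\quad t_b\in\mathbb Z_{\geq0}.
\end{equation}

For $b\in\mathcal B$, let $P_b$ be the parabolic subgroup of those $p$ for which $b^{-t}pb^t$ stays bounded as $t\to\infty$. Let $V_b=\{v\mid b^tvb^{-t}\to1\}$ be the unipotent radical of the opposite parabolic. The set $V_bP_b$ is open in $G$. Fix a compact neighborhood $V_b^0$ of $1$ in $V_b$. There is $c>0$ such that
\begin{equation}\label{contract}
\|av^{\pm1}a^{-1}-1\|=O(e^{-ct_b})\quad\text{for }v\in V_b^0\text{ and }a=\prod_{b'\in\mathcal B}(b')^{t_{b'}},\ t_{b'}\geq0.
\end{equation}

With the Tits metric $\angle$, each $\partial X_j$ is a $CAT(1)$ spherical building of dimension at least $k-1$. Let $e(x,\xi,t)$ be the point at distance $t$ from $x\in X_j$ on the ray to $\xi\in\partial X_j$. By $CAT(0)$ comparison,
\begin{equation}\label{ray}
d\big(e(x,\xi,t),e(x',\xi',t')\big)\leq d(x,x')+t\,\angle(\xi,\xi')+|t-t'|.
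\end{equation}

\subsection{Height functions}\label{heights}
We write $\avg$ for an average with respect to Haar measure. Let $D\geq2$. A Borel function $f:G\to[1,\infty)$ is a \emph{$D$-height function} if
\begin{align}
f(gh)&\leq De^{D|h|}f(g),\tag{H1}\\
\avg_{v\in V_b^0}f(gvb^t)&\leq De^{-t/D}f(g)+D\tag{H2}
\end{align}
for all $g,h\in G$, all $b\in\mathcal B$ and all integers $t\geq0$. Its \emph{core} is
$$Z_f=\{g\in G\mid f(g)\leq2D\}.$$
Taking $t=\lceil D\log f(g)\rceil$ in (H2) shows that the core is nonempty and that
\begin{equation}\label{depth}
d(g,Z_f)=O(1+\log f(g)).
\end{equation}
For $x\in X$ we write $f(x)=f(g_x)$. By (H1), the values of $f$ at points a bounded distance apart are comparable.

Our results follow from three propositions, which are proved in Sections \ref{secfill}, \ref{secdisc} and \ref{secsparse} respectively.

\begin{proposition}\label{fill}
The core of a $D$-height function is undistorted below dimension $k$, with distortion constants depending only on $G$ and $D$.
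\end{proposition}

\begin{proposition}\label{disc}
Let $G$ be real, with its simple factors as blocks. There are $\gamma>0$ and $D$ such that $1+\lambda\I^{-\gamma}$ is a $D$-height function for every discrete $\Lambda\leqslant G$ and every $0<\lambda\leq1$.
\end{proposition}

\begin{proposition}\label{spec}
Let $G$ be as in Theorem \ref{sparse}, with a single block. There is $D$ such that for every $H\geq1$ there are $\eta,C>0$ as follows. If $\Lambda$ and $E$ are as in Theorem \ref{sparse}, then there is a function $f$ on $\Lambda\backslash G$, whose lift to $G$ is a $D$-height function, with $f>H$ on $E$ and $\|f-1\|_2^2\leq C\mu(E^+)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\epsilon_0=(2D-1)^{-1/\gamma}$, and apply Proposition \ref{disc} with $\lambda=(2D-1)\epsilon^\gamma$. The core of the resulting function is exactly $G_\epsilon(\Lambda)$. Now apply Proposition \ref{fill}.
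\end{proof}

\begin{proof}[Proof of Corollary \ref{riem}]
A small nonzero $Y\in\mathfrak g$ has $\exp Y\neq1$ and $|\exp Y|=O(\|Y\|)$. So there is $\epsilon_1\leq\epsilon_0$, depending only on $G$ and $\epsilon$, such that $\I(g)\geq\epsilon_1$ whenever $go$ lies over $M_{\geq\epsilon}$.

Lift the loop to $X$ and mark $\lceil\ell\rceil+2$ equally spaced points on it. This gives a $1$-coarse loop in $G_{\epsilon_1}(\Lambda)$, which bounds a coarse disk in $G$ of volume $O(\ell^2)$. Theorem \ref{main} replaces that disk by one in $G_{\epsilon_1}(\Lambda)$ of bounded scale and volume $O(\ell^2)$. Realize the edges by geodesics in $X$. Fill the triangles, and the bigons between the boundary edges and the original loop, by geodesic cones. The resulting disk has area $O(\ell^2)$. It lies in a bounded neighborhood of $G_{\epsilon_1}(\Lambda)o$, and hence in $G_{\epsilon_2}(\Lambda)o$ for some $\epsilon_2$ comparable to $\epsilon_1$.

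It remains to bound the injectivity radius at $go$ when $\I(g)\geq\epsilon_2$. Cover $\{h\mid |h|\leq1\}$ by $m$ sets $W$ with $W^{-1}W\subseteq\exp\{\|Y\|<\epsilon_2\}$. Suppose $h\in g^{-1}\Lambda g$ and $|h|\leq1/m$. Two of $1,h,\dots,h^m$ lie in the same $W$, so they are equal. As $\Lambda$ is torsion-free, $h=1$. We may therefore take $\epsilon'=1/(2m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
Apply Proposition \ref{spec} with $H=2D$, and let $\widehat E=\{f>2D\}$. Then $E\subseteq\widehat E$ and $\mu(\widehat E)\leq\|f-1\|_2^2$. The set $Z$ is the core of $f$, so Proposition \ref{fill} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{infinity}]
Let $D$ be the sum of the constants in Propositions \ref{disc} and \ref{spec}. Let $f_1=1+\epsilon^\gamma\I^{-\gamma}$, and let $f_2$ be given by Proposition \ref{spec} for $H=2D$ and the image of $E$. Then $f_1+f_2$ is a $D$-height function. Its core $Z$ misses $\Lambda E$ and lies in $G_{c\epsilon}(\Lambda)$, where $c=(2D)^{-1/\gamma}$. It contains every point of $G_\epsilon(\Lambda)$ at which $f_2\leq2$.

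The function $f_2$ constructed in Section \ref{secsparse} has the property that $f_2-1$ takes comparable values at points a bounded distance apart; see \eqref{harnack}. Unit balls in $\Lambda\backslash G$ centered in the $\epsilon$-thick part have measure bounded below in terms of $\epsilon$. Since $f_2-1\in L^2$, the points of $\Lambda\backslash G_\epsilon(\Lambda)$ at which $f_2>2$ form a relatively compact set. This gives $E'$.
\end{proof}

\subsection{Two further lemmas}
The first lemma says that a very small random perturbation moves a distant point to bounded height on average.

\begin{lemma}\label{perturb}
There is $C_1=O(1)$ with the following property. Let $f$ be a $D$-height function, let $\ell\geq1$, and suppose $f(g)\leq e^\ell$. If $z$ is balanced of radius at least $C_1\ell$ and $\epsilon=e^{-\ell}$, then
$$\avg_{w\in B_\epsilon}f(gwz)=O(1).$$
\end{lemma}

\begin{proof}
Write $\mathcal B=\{b_1,\dots,b_q\}$. By \eqref{bal} and (H1) we may replace $f(gwz)$ by $f(gw\kappa a)$, where $a=\prod b_i^{t_i}$. Let $T$ be a positive integer, and put
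$$a_0=\prod b_i^{\min(t_i,T)},\qquad u_i=t_i-\min(t_i,T),\qquad J=\{i\mid u_i>0\}.$$
For $v=(v_i)\in\prod_{i\in J}V_{b_i}^0$, define $y(v)$ by
$$\kappa a_0\prod_{i\in J}(v_ib_i^{u_i})=y(v)\,\kappa a.$$
Then $y(v)$ is the product over $i\in J$ of the conjugates of $v_i$ by $\kappa a_0\prod_{j<i}b_j^{u_j}$. For $i\in J$ the exponent of $b_i$ in $a_0$ is $T$. So by \eqref{contract} we can choose $T=O(\ell)$, independently of $C_1$, such that $y(v)\in B_\epsilon$ for all $v$. Then $B_\epsilon\subseteq B_{3\epsilon}y(v)$, and since $G$ is unimodular,
$$\avg_{w\in B_\epsilon}f(gw\kappa a)=O\Big(\avg_{w\in B_{3\epsilon}}\ \avg_v\ f\big(gw\kappa a_0\textstyle\prod_{i\in J}(v_ib_i^{u_i})\big)\Big).$$
By (H1), $f(gw\kappa a_0)\leq e^{O(\ell)}$. Apply (H2) once for each $i\in J$, starting with the last. The inner average is then at most
$$D^q\exp\Big(O(\ell)-\frac1D\sum u_i\Big)+qD^q.$$
Finally, $\sum u_i\geq\sum t_i-qT$, and the radius of $z$ is $O(1+\sum t_i)$. So the exponent is negative when $C_1$ is large.
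\end{proof}

The second lemma is the only place in the proof of Proposition \ref{fill} where the rank is used. We give every simplex the metric of a regular Euclidean simplex with unit edges.

\begin{lemma}\label{directions}
Fix a block $X_j$ and a finite simplicial complex $N$ with $\dim N<k$. To each family $c=(c_\sigma)$ of chambers of $\partial X_j$, indexed by the simplices of $N$, one can assign a map $\xi_c:N\to\partial X_j$ such that
\begin{enumerate}[(i)]
\item $\xi_c$ is $O(1)$-Lipschitz on each simplex, for the Tits metric;
\item for $y\in\sigma$, the point $\xi_c(y)$ is a Borel function of $(c_\tau)_{\tau\subseteq\sigma}$, for the cone topology; and
\item $\xi_{gc}=g\xi_c$ for all $g\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta$ be the type map from $\partial X_j$ to the model chamber. It is $1$-Lipschitz and $G$-invariant. Let $\iota$ be the opposition involution of the model chamber.

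Send each vertex $v$ to the barycenter of $c_v$. Suppose $\xi_c$ has been defined on $\partial\sigma$. The set $\iota\theta\xi_c(\partial\sigma)$ is an $O(1)$-Lipschitz image of a sphere of dimension at most $k-2$, and the model chamber has dimension at least $k-1$. So the $2\eta$-neighborhood of this set has volume $O(\eta)$. For some $\eta>0$ depending only on $G$ and $\dim\sigma$, a fixed finite ordered $\eta$-net in the model chamber therefore contains a point at distance at least $\eta$ from the set. Take the first such point, and let $p$ be the point of $c_\sigma$ of that type.

Every $q\in\xi_c(\partial\sigma)$ satisfies $\angle(p,q)\leq\pi-\eta$. Otherwise $p$ would be at distance less than $\eta$ from the antipode of $q$ in an apartment containing both, and that antipode has type $\iota\theta(q)$. So we can extend $\xi_c$ over $\sigma$ by sending the barycenter to $p$ and coning along the unique geodesics from $p$. By $CAT(1)$ comparison, the Lipschitz constant of the extension is bounded in terms of $\eta$ and the Lipschitz constant on $\partial\sigma$.

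The construction is equivariant. It is Borel because the relative position of two chambers is a Borel function, and the geodesics used vary continuously while the relative position is fixed.
\end{proof}

\section{Filling in the Core of a Height Function}\label{secfill}

Throughout this section $f$ is a $D$-height function and $Z=Z_f$. We first construct replacements whose height is bounded on average. From these we deduce a polynomial filling inequality in $Z$, and then we combine the two.

\begin{lemma}\label{random}
Let $N$ be a finite simplicial complex with $\dim N<k$. Suppose each vertex $i$ carries a point $x_i\in X$ and a number $r_i\geq1$ with $\log f(x_i)=O(r_i)$. Suppose also that $r_{i'}=O(r_i)$ and $d(x_i,x_{i'})=O(r_i)$ for adjacent $i,i'$. Let $r_\sigma=\max_{i\in\sigma}r_i$. Then there is a random map $\Omega:N\to X$ such that
\begin{enumerate}[(i)]
\item $\Omega$ is $O(r_\sigma)$-Lipschitz on each simplex $\sigma$, and $d(\Omega(i),x_i)=O(r_i)$ for each vertex $i$; and
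\item $\EE f(\Omega(y))=O(1)$ for every $y\in N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By repeated geodesic coning, extend $i\mapsto x_i$ to a map $x:N\to X$ that is $O(r_\sigma)$-Lipschitz on each $\sigma$. Let $R:N\to\mathbb R$ be affine on simplices with $R(i)=Lr_i$, where $L=O(1)$ is chosen below.

For each simplex $\tau$, pick a vertex $i$ of $\tau$ and put $g_\tau=g_{x_i}$. Choose chambers $c_\tau$ of $\partial X$ independently, with laws $(g_\tau)_*\nu$. A chamber of $\partial X$ consists of one chamber in each $\partial X_j$, so Lemma \ref{directions} gives maps $\xi^j_c:N\to\partial X_j$. Define
$$\Omega_c(y)=\Big(e\big(x(y)_j,\ \xi^j_c(y),\ R(y)\big)\Big)_{j=1}^s.$$
Conclusion (i) follows from \eqref{ray}.

For (ii), fix $y\in\sigma$ and let $g=g_{x(y)}$. We have $\log f(g)=O(r_\sigma)$, and $d(g,g_\tau)=O(r_\sigma)$ for all $\tau\subseteq\sigma$. So there is $\ell\geq1$, with $\ell=O(r_\sigma)$ independently of $L$, such that $f(g)\leq e^\ell$ and
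$$g_\tau^{-1}(gwg^{-1})g_\tau\in B_1\qquad\text{for all }\tau\subseteq\sigma\text{ and }w\in B_\epsilon,\text{ where }\epsilon=e^{-\ell}.$$
Fix $w\in B_\epsilon$ and let $h=gwg^{-1}$. By the last display, the laws of $c_\tau$ and $hc_\tau$ are comparable for each face $\tau$ of $\sigma$. There are boundedly many faces, so the joint laws are comparable too. Hence
$$\EE f(\Omega_c(y))=O\big(\EE f(\Omega_{hc}(y))\big).$$
The element $h$ moves $x(y)$ a bounded distance. By equivariance and \eqref{ray}, the point $\Omega_{hc}(y)$ is at bounded distance from $h\Omega_c(y)=gwz_c$, where $z_c=g^{-1}\Omega_c(y)$. Averaging over $w$ gives
$$\EE f(\Omega_c(y))=O\Big(\EE\avg_{w\in B_\epsilon}f(gwz_c)\Big).$$
The point $z_c$ is balanced of radius $R(y)$, and $R(y)\geq C_1\ell$ if $L$ is large enough. By Lemma \ref{perturb}, the inner average is bounded for every $c$.
\end{proof}

For a simplex $\sigma$ of a coarse complex, let $f(\sigma)$ be the largest value of $f$ at the image of a vertex of $\sigma$.

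\begin{lemma}\label{average}
Let $(\Sigma,\phi)$ be an $r$-coarse complex in $G$ with $\dim\Sigma<k$, and let $\Sigma_0$ be a subcomplex in $Z$. Then $\Sigma$ has an $O(1)$-coarse replacement $\Sigma'$ rel $\Sigma_0$ in $G$ with
$$\sum_{\sigma\in\Sigma'}f(\sigma)=O(\vol\Sigma).$$
\end{lemma}

\begin{proof}
We may enlarge $\Sigma_0$ to consist of all simplices whose vertices are mapped to $Z$. Put $\rho(x)=1+d(x,Zo)$ for $x\in X$, and write $\bar v=\phi(v)o$ for a vertex $v$.

\emph{Step 1: random labels.} The space $X$ has finite Nagata dimension \cite{LS}. This means that for each integer $m\geq0$ there is a cover $\mathcal U_m$ of $X$ by sets of diameter $O(2^m)$ such that every closed ball of radius $2^m$ meets boundedly many of them. For each index $i=(m,U)$ with $U\in\mathcal U_m$, choose $x_i\in U$, let $r_i=2^m$, and define
$$\psi_i(x)=-2^{-m}d(x,U)-|\log_2\rho(x)-m|.$$
At every $x$ some $\psi_i$ is at least $-1/2$. Call $i$ a \emph{candidate} at $x$ if $\psi_i(x)>-1$. There are boundedly many candidates at $x$. For each of them, $r_i$ is comparable to $\rho(x)$ and $d(x,x_i)=O(r_i)$. In particular $\log f(x_i)=O(r_i)$, by (H1).

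Let the $\zeta_i$ be independent and uniform in $(0,1/2)$. Give each vertex $v\notin\Sigma_0$ the label $\pi(v)=i$ that maximizes $\psi_i(\bar v)+\zeta_i$. This index is a candidate at $\bar v$, and it is almost surely unique. Give each vertex $v\in\Sigma_0$ a label of its own, $\pi(v)=v$, with $x_v=\bar v$ and $r_v=1$.

Let $N$ be the complex whose simplices are the sets $\pi(\tau)$ for $\tau\in\Sigma$. Then $\pi:\Sigma\to N$ is simplicial, and it identifies $\Sigma_0$ with a subcomplex $N_0$ such that $\pi^{-1}(N_0)=\Sigma_0$. The values of $\rho$ at adjacent vertices are comparable, so $N$ satisfies the hypotheses of Lemma \ref{random}.

\emph{Step 2: most deep simplices collapse.} For a simplex $\tau$ of $\Sigma$, fix a vertex $v$ and let $\rho_\tau=\rho(\bar v)$. We claim that
\begin{equation}\label{collapse}
\EE\,\rho_\tau^{\dim\pi(\tau)}=O(1).
\end{equation}
If $\tau$ meets $\Sigma_0$, then $\rho_\tau\leq1+r$ and the claim is clear. Otherwise, consider the boundedly many indices that are candidates at some vertex of $\tau$. For each of them, $\psi_i$ varies by $O(1/\rho_\tau)$ over the vertices of $\tau$. So if $j+1$ distinct indices all occur as labels on $\tau$, then their numbers $\psi_i(\bar v)+\zeta_i$ lie within $O(1/\rho_\tau)$ of one another. By independence, this has probability $O(\rho_\tau^{-j})$. The claim follows.

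By \eqref{collapse} we can fix the labels so that $\sum_\tau\rho_\tau^{\dim\pi(\tau)}=O(\vol\Sigma)$.

\emph{Step 3: subdivision.} Leave $N_0$ unchanged. Subdivide the other simplices $\sigma$ of $N$ of positive dimension, in order of increasing dimension, as $\lceil r_\sigma\rceil$-layer cones on their subdivided boundaries. Call the result $N'$. Since $r_\sigma$ is comparable to $r_{\sigma'}$ for every face $\sigma'$ of $\sigma$, induction shows that $\sigma$ is cut into $O(r_\sigma^{\dim\sigma})$ simplices of diameter $O(1/r_\sigma)$.

The sets $\tau\cap\pi^{-1}(\sigma')$, for $\tau\in\Sigma$ and $\sigma'\in N'$, form a subdivision of $\Sigma$ into convex polytopes, each with boundedly many faces. The simplex $\tau$ contains $O(\rho_\tau^{\dim\pi(\tau)})$ of them, and $\Sigma_0$ is not subdivided. Triangulate each polytope not in $\Sigma_0$ as a cone on its boundary, again in order of increasing dimension. This gives a subdivision $\Sigma'$ of $\Sigma$ that contains $\Sigma_0$ and has volume $O(\vol\Sigma)$.

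\emph{Step 4: the new map.} Take $\Omega$ from Lemma \ref{random}. Put $\phi'=\phi$ on $\Sigma_0$, and $\phi'(v)=g_{\Omega(\pi(v))}$ for all other vertices of $\Sigma'$. In both cases $\phi'(v)o$ is at bounded distance from $\Omega(\pi(v))$. Each simplex of $\Sigma'$ is mapped by $\pi$ into a simplex of $N'$, whose image under $\Omega$ has bounded diameter. So $\phi'$ is $O(1)$-coarse, and $\EE f(\sigma)=O(1)$ for every $\sigma\in\Sigma'$. Some outcome of $\Omega$ therefore satisfies the required inequality.
\end{proof}

\begin{lemma}\label{poly}
Let $r\geq2$. There is $p=O(1)$ such that to each tuple $z=(z_0,\dots,z_j)$ in $Z$ with $j<k$ one can assign a triangulation $S(z)$ of the standard $j$-simplex, with an $O(1)$-coarse map to $Z$ that sends the corners to $z_0,\dots,z_j$, so that
\begin{enumerate}[(i)]
\item $S(z)$ restricts on each face to the complex assigned to the corresponding subtuple;
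\item if $\diam z\leq r$, then $S(z)$ is the undivided simplex, and otherwise every simplex of $S(z)$ not contained in the boundary has an interior vertex; and
\item $\vol S(z)=O((1+\diam z)^p)$.
\end{enumerate}
\end{lemma}

Given a complex with a map from its vertices to $Z$, we can order the vertices and substitute $S(z)$ for each simplex, where $z$ is the image of its vertex tuple. By (i) and (ii), the result is a simplicial complex homeomorphic to the original one. We call this operation \emph{substitution}.

\begin{proof}
We use induction on $j$, the case $j=0$ being trivial. For fixed $j\geq1$ we use a second induction on $\lceil\ell\rceil$, where $\ell=\diam z$. If $\ell\leq r$, then (ii) defines $S(z)$. Suppose $\ell>r$. The proper subtuples of $z$ give an $O(1)$-coarse triangulation $T$ of the boundary of the simplex. The volume of $T$ and the diameter of its image are $O(\ell^q)$ for some $1\leq q=O(1)$.

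Let $\ell_0\geq4$ be a constant, chosen below. If $\ell\leq\ell_0$, let $S(z)$ be the cone on $T$, with the apex mapped to $z_0$.

Suppose $\ell>\ell_0$. A layered cone on $T$ is an $O(1)$-coarse ball in $G$ of volume $O(\ell^{2q})$. Lemma \ref{average} replaces it, rel $T$, by an $O(1)$-coarse ball $\Sigma'$ with $\sum_\sigma f(\sigma)=O(\ell^{2q})$. In particular, both the volume of $\Sigma'$ and the values of $f$ on it are $O(\ell^{2q})$. Using \eqref{depth}, move each vertex that is not in $Z$ a distance $O(\log\ell)$ into $Z$. Now the image of every simplex has diameter $O(\log\ell)$. The constants in this paragraph do not depend on $\ell_0$, so for large $\ell_0$ these diameters are at most $\sqrt\ell$. By the two inductions we may apply substitution to $\Sigma'$. The result is a ball in $Z$ whose boundary $T^*$ is obtained from $T$ by substitution.

We restore the boundary with a collar. Triangulate $T\times\{0\}$ as $T$ and $T\times\{1\}$ as $T^*$. For each simplex $\tau$ of $T$, in order of increasing dimension, triangulate $\tau\times[0,1]$ as a cone on its boundary, and map the apex to the image of a vertex of $\tau$. The image of $\tau$ has bounded diameter, so the complex substituted for $\tau$ has bounded volume and diameter. Hence the collar has bounded scale and volume $O(\ell^q)$. Let $S(z)$ be the union of the ball and the collar. It is a ball with boundary $T$, and it satisfies (i) and (ii).

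The scale does not grow during the second induction. Indeed, every simplex of $S(z)$ lies in a collar, in a cone made for a tuple of diameter at most $\ell_0$, or in an undivided simplex of diameter at most $r$, and each of these has bounded scale.

Finally, let $n(\ell)$ be the supremum of $\vol S(z)$ over the $(j+1)$-tuples of diameter at most $\ell$. There is $C$, independent of $\ell_0$, such that the complex just constructed has volume at most $C\ell^{2q}n(\sqrt\ell)$. Taking $\ell_0\geq C$, we get by induction that $n(\ell)\leq n(\ell_0)\,\ell^{4q+2}$ for all $\ell\geq1$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{fill}]
Let $\Sigma$ be $r$-coarse with $r\geq2$ and $\dim\Sigma<k$, and let $\Sigma_0$ be a subcomplex in $Z$. Take $\Sigma'$ from Lemma \ref{average}. Using \eqref{depth}, move each vertex that is not in $Z$ into $Z$. The image of a simplex $\sigma$ now has diameter $O(1+\log f(\sigma))$, where $f(\sigma)$ denotes the value before the move.

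Now apply substitution. The simplices of $\Sigma_0$ have diameter at most $r$, so they are unchanged. We obtain an $O(1)$-coarse replacement for $\Sigma$ rel $\Sigma_0$ in $Z$, of volume
$$\sum_{\sigma\in\Sigma'}O\big((1+\log f(\sigma))^p\big)=\sum_{\sigma\in\Sigma'}O(f(\sigma))=O(\vol\Sigma).\qedhere$$
\end{proof}

\section{Arbitrary Discrete Subgroups}\label{secdisc}

We now prove Proposition \ref{disc}. Here $G$ is real, the blocks are its simple factors, and $n=\dim G$. The idea is to model the small elements of a discrete group by a discrete additive subgroup of $\mathfrak g$.

\begin{lemma}\label{zass}
There are $\eta>0$ and an integer $m\geq1$ as follows. For every discrete $\Lambda\leqslant G$ there is a discrete additive subgroup $\Delta$ of a nilpotent subalgebra of $\mathfrak g$ such that $\exp(m\Delta)\subseteq\Lambda$, and such that $\Delta$ contains every $Y$ with $\|Y\|<\eta$ and $\exp Y\in\Lambda$.
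\end{lemma}

\begin{proof}
Let $\mathcal Y=\{Y\mid\|Y\|<\eta,\ \exp Y\in\Lambda\}$. By the theorem of Zassenhaus and Kazhdan--Margulis \cite[Theorem 8.16]{Rag}, there is $\eta$, independent of $\Lambda$, such that $\exp\mathcal Y$ lies in a connected nilpotent Lie subgroup of $G$. In a suitable complex basis, the elements of that subgroup are block diagonal, and each block is a scalar plus a strictly upper triangular matrix. For small $\eta$, each $Y\in\mathcal Y$ is given by the logarithm series in $\exp Y$, so it has the same form. Thus $\mathcal Y$ generates a nilpotent subalgebra $\mathfrak l\subseteq\mathfrak g$.

Let $L$ be the simply connected group with Lie algebra $\mathfrak l$, and let $\Gamma$ be the preimage of $\Lambda$ under the immersion $L\to G$. Then $\Gamma$ is discrete and $\mathcal Y\subseteq\log\Gamma$. A discrete subgroup of $L$ is generated by at most $\dim L\leq n$ elements \cite[Chapter II]{Rag}. So $\Gamma$ is a quotient of the free nilpotent group $F$ of class $n$ on $n$ generators, and the quotient map extends to a homomorphism from the real Malcev completion of $F$ to $L$.

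By a theorem of Moore \cite[Proposition 5.4.8]{CG}, there are subgroups $F_1\leqslant F\leqslant F_2$ of that completion such that $\log F_1$ and $\log F_2$ are additive lattices. Choose $m$, depending only on $n$, with $m\log F_2\subseteq\log F_1$. Let $\Delta$ be the image of $\log F_2$ in $\mathfrak l$. Then $m\Delta\subseteq\log\Gamma\subseteq\Delta$, and the first inclusion shows that $\Delta$ is discrete.
\end{proof}

Fix $b\in\mathcal B$. Let $W\subseteq V_b$ be the exponential of a closed ball in the Lie algebra of $V_b$, large enough to contain $V_b^0$ in its interior. We let $G$ act on $\bigwedge^j\mathfrak g$ through the adjoint representation. The next lemma is a variant of an observation of Shah \cite{Sha}.

\begin{lemma}\label{expand}
There is $c>0$ as follows. If $j\geq1$ and $w=Y_1\wedge\dots\wedge Y_j$, where the $Y_i$ lie in a nilpotent subalgebra of $\mathfrak g$, then for all $t\geq0$,
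$$\max_{v\in W}\|b^{-t}v^{-1}w\|\geq ce^{ct}\|w\|.$$
\end{lemma}

\begin{proof}
The element $b^{-1}$ acts diagonalizably on $\bigwedge^j\mathfrak g$, with positive eigenvalues. Let $U$ be the sum of its eigenspaces with eigenvalue at most $1$. This is the set of vectors $u$ for which $b^{-t}u$ stays bounded, so it is $P_b$-invariant.

A subspace generates a nilpotent subalgebra exactly when all brackets of $n+1$ of its elements vanish. This is a closed condition, so the unit vectors $w$ as in the statement form a compact set. It is therefore enough to show that for each of them, $v^{-1}w\notin U$ for some $v\in W$.

Suppose not. Then $P_bW^{-1}w\subseteq U$. Since $P_bW^{-1}$ has nonempty interior and $G$ is connected, analyticity gives $Gw\subseteq U$. On the span of $Gw$, the element $b^{-1}$ has determinant $1$ and eigenvalues at most $1$, so it acts trivially. As $b$ is noncentral in every simple factor, all of $G$ acts trivially there. Then $Y_1,\dots,Y_j$ span a nonzero nilpotent ideal of $\mathfrak g$, which is impossible.
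\end{proof}

For a discrete subgroup $\Delta$ of a Euclidean space, let $\lambda_1(\Delta)$ be the length of a shortest nonzero vector, and let $\covol\Delta$ be the covolume of $\Delta$ in its span. We use Kleinbock's form \cite[Theorem 2.2]{Kle} of the nondivergence theorem of Kleinbock--Margulis \cite{KM}.

\begin{theorem}[Kleinbock, Kleinbock--Margulis]\label{nondiv}
Given $n$, there are $C,\alpha>0$ as follows. Let $B$ be a ball in $\mathbb R^d$ with $d\leq n$, let $h:\mathbb R^d\to\mathrm{GL}_n(\mathbb R)$ be polynomial of degree at most $n$, and let $\Delta\leqslant\mathbb R^n$ be discrete and nonzero. Suppose $\rho>0$ satisfies $\sup_{x\in B}\covol(h(x)\Delta')\geq\rho^{\operatorname{rank}\Delta'}$ for every nonzero $\Delta'\leqslant\Delta$. Then for $0<\epsilon\leq\rho$, the proportion of $x\in B$ with $\lambda_1(h(x)\Delta)<\epsilon$ is at most $C(\epsilon/\rho)^\alpha$.
\end{theorem}

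The theorem in \cite{Kle} is stated for the standard lattice, for $\rho\leq1$, and for continuous maps whose covolume functions are $(C,\alpha)$-good. To obtain the form above, rescale $\Delta$, and replace $h(x)$ by the positive square root of the Gram matrix of the image of a basis of $\Delta$. The covolumes are square roots of polynomials of bounded degree, so they are uniformly good.

\begin{proof}[Proof of Proposition \ref{disc}]
Let $\gamma=\alpha/2$ and $f=1+\lambda\I^{-\gamma}$. Since $\I(gh)\geq\I(g)/\|\Ad h\|$, the function $f$ is continuous and satisfies (H1).

Fix $g\in G$ and $b\in\mathcal B$, and let $T$ be a positive integer. Apply Lemma \ref{zass} to $g^{-1}\Lambda g$ to obtain $\Delta$. Then $\lambda_1(\Delta)\geq\I(g)/m$. If $Y$ occurs in the definition of $\I(gh)$, then $\Ad(h)Y$ either lies in $\Delta$ or has norm at least $\eta$. Therefore
\begin{equation}\label{model}
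\I(gh)\geq\min\big\{\lambda_1(\Ad(h^{-1})\Delta),\ \eta/\|\Ad h\|\big\},
\end{equation}
where $\lambda_1(0)=\infty$.

By Minkowski's theorem, a subgroup of $\Delta$ of rank $j$ has covolume at least a constant times $\I(g)^j$. Lemma \ref{expand} then shows that the polynomial map $x\mapsto\Ad(b^{-T}\exp(-x))$, on the ball $\log W$, satisfies the hypothesis of Theorem \ref{nondiv} with $\rho=c'e^{c'T}\I(g)$, where $c'>0$ depends only on $G$. Since $\gamma<\alpha$, integrating the tail estimate gives
$$\avg_{v\in W}\lambda_1\big(\Ad(b^{-T}v^{-1})\Delta\big)^{-\gamma}=O(\rho^{-\gamma})=O\big(e^{-c'\gamma T}\I(g)^{-\gamma}\big),$$
with constants independent of $T$.

Fix $T$, depending only on $G$, so large that the last bound is at most $\frac12\I(g)^{-\gamma}$. By \eqref{contract} we may also require that every product
$$y=\prod_{i=1}^{l-1}b^{iT}v_ib^{-iT},\qquad l\geq1,\quad v_i\in W,$$
is so close to $1$ in $V_b$ that $V_b^0\subseteq Wy$.

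Define $Q\varphi(g)=\avg_{v\in W}\varphi(gvb^T)$. By \eqref{model} and the choice of $T$, we have $Qf\leq\frac12f+O(1)$, uniformly in $\lambda\leq1$. Hence $Q^lf\leq2^{-l}f+O(1)$. On the other hand, $Q^lf(g)$ is the average of $f(gv_0y\,b^{lT})$ over $v_0,\dots,v_{l-1}\in W$. Since $V_b^0\subseteq Wy$ and $V_b$ is unimodular,
$$\avg_{v\in V_b^0}f(gvb^{lT})=O\big(Q^lf(g)\big)=O\big(2^{-l}f(g)+1\big).$$
This is (H2) for multiples of $T$. The other values of $t$ follow from (H1).
\end{proof}

\section{Sparse Sets}\label{secsparse}

It remains to prove Proposition \ref{spec}. Let $Y=\Lambda\backslash G$. For a right $K$-invariant function $\varphi$ on $Y$ and $a\in G$, put
$$A_a\varphi(y)=\avg_{\kappa\in K}\varphi(y\kappa a).$$
Let $\bar\varphi$ be the mean of $\varphi$ if $\mu(Y)<\infty$, and $0$ otherwise.

We use the following theorem of Oh \cite{Oh}. Consider a simple factor of rank at least $2$ over a field of characteristic other than $2$. In every unitary representation of it without nonzero invariant vectors, the matrix coefficients of unit vectors fixed by the stabilizer of $o$ are $O(e^{-c|g|})$. Here $c>0$ and the implied constant do not depend on the representation.

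There is now a single block, so each $b\in\mathcal B$ lies in one simple factor. Since $\Lambda$ is admissible, there is $\delta>0$, depending only on $G$, such that
\begin{equation}\label{decay}
\|A_{b^t}\varphi-\bar\varphi\|_2=O(e^{-2\delta t})\,\|\varphi\|_2
\end{equation}
for all $b\in\mathcal B$, all $t\geq0$ and all right $K$-invariant $\varphi\in L^2(Y)$.

Fix $C_0$ so large that $e^{-C_0|h|}$ is integrable on $G$, and normalize this function to a probability density $\omega$. Define $\mathcal S\varphi(y)=\int_G\varphi(yh)\omega(h)\,dh$. The operator $\mathcal S$ has norm at most $1$ on $L^2(Y)$, preserves means, and produces right $K$-invariant functions. For $\varphi\geq0$, the triangle inequality gives
\begin{equation}\label{harnack}
\mathcal S\varphi(yh)\leq e^{C_0|h|}\,\mathcal S\varphi(y).
\end{equation}
Since $(G,K)$ is a Gelfand pair, $\mathcal S$ commutes with $A_a$ on nonnegative right $K$-invariant functions.

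\begin{proof}[Proof of Proposition \ref{spec}]
By \eqref{decay}, we can fix $T$, depending only on $G$, such that
$$\sum_{b\in\mathcal B}\sum_{t\geq T}e^{\delta t}\|A_{b^t}\varphi-\bar\varphi\|_2\leq\tfrac12\|\varphi\|_2$$
for all $\varphi$ as above. Let $L=H/\int_{|h|<1}\omega$ and $\eta=1/(4L^2)$. Define nonnegative Borel functions on $Y$ by $u_0=0$ and
$$u_{l+1}=L\mathbf 1_{E^+}+\sum_{b\in\mathcal B}\sum_{t\geq T}e^{\delta t}\max\{A_{b^t}\mathcal Su_l-1,\ 0\}.$$
The right side is monotone in $u_l$, so the sequence is increasing.

We claim that $\|u_l\|_2\leq2L\mu(E^+)^{1/2}$ for all $l$. Suppose this holds for $l$. Then $\bar u_l\leq1$, by the Cauchy--Schwarz inequality and the choice of $\eta$. So each maximum in the sum is at most $|A_{b^t}\mathcal Su_l-\bar u_l|$, and
$$\|u_{l+1}\|_2\leq L\mu(E^+)^{1/2}+\tfrac12\|u_l\|_2\leq2L\mu(E^+)^{1/2}.$$
This proves the claim.

Let $u=\lim u_l$ and $f=1+\mathcal Su$. Then $\|f-1\|_2^2\leq4L^2\mu(E^+)$. By \eqref{harnack}, $f$ is finite everywhere and satisfies (H1). If $y\in E$, then $u(yh)\geq L$ whenever $|h|<1$, so $f(y)>H$.

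By monotone convergence, $A_{b^t}\mathcal Su\leq e^{-\delta t}u+1$ everywhere for $t\geq T$. Apply $\mathcal S$ to both sides and commute it with $A_{b^t}$ to get
$$A_{b^t}\mathcal S\mathcal Su\leq e^{-\delta t}\mathcal Su+1.$$
By \eqref{harnack}, $\mathcal Su=O(\mathcal S\mathcal Su)$ pointwise. Hence
\begin{equation}\label{sphere}
A_{b^t}f=O(e^{-\delta t}f+1).
\end{equation}
For $t<T$ the same bound follows from (H1). The constants here do not depend on $H$.

Finally, we pass from averages over $K$ to averages over $V_b^0$. The map $v\mapsto vP_b$ embeds $V_b$ as an open subset of $G/P_b$. It carries Haar measure on $V_b^0$ to a measure of bounded density with respect to the $K$-invariant one. If $v\in V_b^0$ and $vP_b=\kappa P_b$ with $\kappa\in K$, then $p=\kappa^{-1}v$ lies in a fixed compact subset of $P_b$. So $b^{-t}pb^t$ is uniformly bounded, and (H1) gives $f(gvb^t)=O(f(g\kappa b^t))$. Therefore
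$$\avg_{v\in V_b^0}f(gvb^t)=O\big(A_{b^t}f(g)\big),$$
and (H2) follows from \eqref{sphere}.
\end{proof}

\begin{thebibliography}{EMM98}

\bibitem[BEW13]{BEW} M. Bestvina, A. Eskin and K. Wortman, \emph{Filling boundaries of coarse manifolds in semisimple and solvable arithmetic groups}, J. Eur. Math. Soc. 15 (2013).

\bibitem[BW07]{BW} K.-U. Bux and K. Wortman, \emph{Finiteness properties of arithmetic groups over function fields}, Invent. Math. 167 (2007).

\bibitem[BZ14]{BZ} C. D. Buenger and C. Zheng, \emph{Non-divergence of unipotent flows on quotients of rank one semisimple groups}, arXiv:1408.2591.

\bibitem[Ces15]{Ces} M. Cesa, \emph{Dehn functions of higher rank arithmetic groups of type $A_n$ in products of simple Lie groups}, arXiv:1510.06429.

\bibitem[CG90]{CG} L. Corwin and F. P. Greenleaf, \emph{Representations of nilpotent Lie groups and their applications, Part I}, Cambridge Univ. Press, 1990.

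\bibitem[Coh14]{Coh} D. B. Cohen, \emph{The Dehn function of $\mathrm{Sp}(2n;\mathbb Z)$}, arXiv:1404.7412.

\bibitem[Dru04]{Dru} C. Dru\c{t}u, \emph{Filling in solvable groups and in lattices in semisimple groups}, Topology 43 (2004).

\bibitem[ECH92]{ECH} D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson and W. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem[EMM98]{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem[GLM21]{GLM} T. Gelander, A. Levit and G. Margulis, \emph{Effective discreteness radius of stabilisers for stationary actions}, arXiv:2103.11875.

\bibitem[Gro93]{Gro} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[Kle08]{Kle} D. Kleinbock, \emph{An extension of quantitative nondivergence and applications to Diophantine exponents}, Trans. Amer. Math. Soc. 360 (2008).

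\bibitem[KM98]{KM} D. Kleinbock and G. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).

\bibitem[K\"oh26]{Koh} R. K\"ohl, \emph{Filling functions of $S$-arithmetic groups over global fields: the Bux--Wortman conjecture}, arXiv:2612.48275.

\bibitem[LMR00]{LMR} A. Lubotzky, S. Mozes and M. S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES 91 (2000).

\bibitem[LN05]{LN} J. R. Lee and A. Naor, \emph{Extending Lipschitz functions via random metric partitions}, Invent. Math. 160 (2005).

\bibitem[LS05]{LS} U. Lang and T. Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005).

\bibitem[LY21]{LY} E. Leuzinger and R. Young, \emph{Filling functions of arithmetic groups}, Ann. of Math. 193 (2021).

\bibitem[Oh02]{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).

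\bibitem[Rag72]{Rag} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem[Sha96]{Sha} N. Shah, \emph{Limit distributions of expanding translates of certain orbits on homogeneous spaces}, Proc. Indian Acad. Sci. Math. Sci. 106 (1996).

\bibitem[You13]{You13} R. Young, \emph{The Dehn function of $\mathrm{SL}(n;\mathbb Z)$}, Ann. of Math. 177 (2013).

\bibitem[You14]{You14} R. Young, \emph{Lipschitz connectivity and filling invariants in solvable groups and buildings}, Geom. Topol. 18 (2014).

\end{thebibliography}
\end{document}
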